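\documentclass{article}
\usepackage{geometry}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\eps}{\varepsilon}
\newcommand{\n}{\mathbf n}
\newcommand{\bn}{\boldsymbol\nu}
\newcommand{\HH}{\mathcal H}
\newcommand{\F}{\mathcal F}
\newcommand{\B}{\mathcal B}
\newcommand{\K}{\mathcal K}
\newcommand{\T}{\mathcal T}
\newcommand{\LL}{\mathcal L}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\fl}{flat}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{The branching set of a junction of immiscible fluids}
\author{Claude}
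\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study partitions of a domain of $\R^3$ which minimize a weighted sum of the areas of their interfaces. For unequal weights, four or more interfaces can meet along a curve, and this curve can split into two. Near every calibrated junction with one possible splitting, we prove that the branching points are isolated. The two curves are piecewise analytic and of class $C^{1,1/2}$, which is optimal, and they separate with order $2j-\frac12$ or $2j$. As a consequence, for four fluids whose tensions are not the mutual distances of four points of a plane, the singular set is a locally finite graph away from a discrete set.
\end{abstract}

\noindent{\footnotesize\textbf{AMS-Subject Classification} 49Q20, 35R35.}

\tableofcontents

\section{Introduction}
\subsection{Junctions of immiscible fluids - an overview}
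A system of $m$ immiscible fluids in an open set $\Omega\subset\R^3$ is a partition $E=(E_1,\dots,E_m)$ of $\Omega$ into sets of locally finite perimeter. Its energy in a set $U$ is
\[
\F(E;U)=\sum_{i<j}\sigma_{ij}\,\HH^2(\Sigma_{ij}\cap U),\qquad \Sigma_{ij}=\partial^*E_i\cap\partial^*E_j .
\]
We always assume that the tensions $\sigma_{ij}=\sigma_{ji}>0$ satisfy $\sigma_{ij}<\sigma_{ih}+\sigma_{hj}$ for distinct $i,j,h$. A \emph{minimizer} is a partition whose energy cannot be lowered by a compactly supported change.

The study of these partitions goes back to Almgren \cite{Al}. White \cite{W2} and Leonardi \cite{Le} proved that the interfaces are smooth almost everywhere. For equal tensions, Taylor \cite{Ta} showed that the singular set consists of triple curves meeting at isolated points, and these curves are analytic by \cite{KNS}. Regularity results for junctions with unequal tensions were announced by White \cite{W1}; see also Morgan \cite{Mo}.

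With unequal tensions, any number of half-planes can form a minimizing cone \cite{LM,Fu}. Their angles can vary along the junction and reach a threshold at which opening a new interface costs nothing to first order. The junction can then split into two junctions of lower density. Such density gaps are excluded by assumption in the theory of cylindrical tangent cones \cite{S1,CES}, and are shown not to occur for minimizers modulo $q$ in \cite{DMS}. Here they do occur. A description like Taylor's therefore depends on the following question: can a junction split and merge infinitely many times near a point?

A similar branching is known for Bernoulli problems \cite{CS,DSV1,FV}. There, $C^{1,\alpha}$ regularity alone says nothing about the size of the branching set. Its local finiteness in the plane was proved in \cite{DSV2,FSV1,FSV2}, by transformations specific to those problems.

\subsection{Statement of the problem}
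We consider cones with a paired calibration in the sense of Lawlor and Morgan \cite{LM}.

\begin{definition}
A \emph{junction} is a family $p=(p_1,\dots,p_m)$ of distinct points of a two-dimensional subspace of $\R^3$ such that, for some $3\le k\le m$ and up to relabeling the fluids:
\begin{itemize}
\item[(i)] $p_1,\dots,p_k$ are the consecutive vertices of a strictly convex polygon, and $|p_i-p_j|=\sigma_{ij}$ for each of its sides;
\item[(ii)] $|p_i-p_j|<\sigma_{ij}$ for all other pairs, except that equality is allowed for one diagonal $\{1,l\}$, where $3\le l\le k-1$.
\end{itemize}
The junction is \emph{critical} if this equality holds, and \emph{stable} otherwise. Its cone $K(p)$ has the chambers $\{X: p_i\cdot X>p_j\cdot X\text{ for all }j\le k,\ j\ne i\}$ for $i\le k$, the other chambers being empty.
\end{definition}

For example, let $\sigma_{12}=\sigma_{23}=\sigma_{34}=\sigma_{41}=1$ and $\sigma_{13}=\sigma_{24}=3/2$. Every unit rhombus with diagonals at most $3/2$ is a junction, and the two extreme rhombi are critical. This picture persists under small changes of the tensions. Our aim is to describe the singular set of a minimizer close to a critical junction.

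\subsection{Notations and main results}
We write $X=(x,y)\in\R^2\times\R$ and $E\triangle E'=\bigcup_iE_i\triangle E_i'$. The indices $1,\dots,k$ are taken modulo $k$.

\begin{theorem}\label{thm:main}
Let $p^0$ be a critical junction in $\R^2\times\{0\}$. There are $\eps_*,r_0>0$ such that every minimizer $E$ in $B_1$ with $|(E\triangle K(p^0))\cap B_1|\le\eps_*$ has the following structure in $\{|x|<r_0,\ |y|<r_0\}$.
\begin{itemize}
\item[(A)] The singular set is the union of the graphs of two curves $a,b\in C^{1,1/2}_{\rm loc}((-r_0,r_0);\R^2)$. The interface consists of $k$ sheets and a strip. The sheet $S_i$ separates $E_i$ from $E_{i+1}$, is bounded by $a$ if $i<l$ and by $b$ if $i\ge l$, and is $C^{1,1/2}$ up to that edge. The strip $S_0$ separates $E_1$ from $E_l$ and joins the two edges where $a\neq b$.
\item[(B)] Let $\B$ be the set of those $y$ for which $a(y)=b(y)$ and the tangent cone there is critical. Then either $\B=(-r_0,r_0)$ and $a=b$ is analytic, or $\B$ is locally finite. On each interval of the complement of $\B$, the curves $a,b$ are analytic and either coincide or are disjoint.
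\item[(C)] If the curves are disjoint on exactly one side of $y_0\in\B$, then on that side
\[
|a(y)-b(y)|=(c+o(1))\,|y-y_0|^{2j-1/2}
\]
for some $c>0$ and some integer $j\geq1$. If they are disjoint on both sides, the same holds with exponent $2j$.
\end{itemize}
\end{theorem}

For four fluids, no assumption on the tangent cones is needed. We call the tensions \emph{planar} if they are the mutual distances of four points of $\R^2$. Planar tensions lie in an algebraic hypersurface, the zero set of the Cayley--Menger determinant.

\begin{theorem}\label{thm:four}
Let $m=4$, let the tensions be non-planar, and let $E$ be a minimizer in $\Omega$. There is a locally finite set $V\subset\Omega$ such that, in $\Omega\setminus V$, the singular set of $E$ is a locally finite graph. Its open arcs are analytic triple or quadruple junctions, and its nodes are described by Theorem \ref{thm:main}.
\end{theorem}

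\begin{theorem}\label{thm:example}
For every critical junction $p^0$ there are minimizers in $B_1$, arbitrarily close to $K(p^0)$, whose edges split with order exactly $3/2$.
\end{theorem}

The guiding idea comes from the work of Ferreri and Velichkov \cite{FV} on two ordered Bernoulli free boundaries, which builds on \cite{CS,DSV1}. Two boundaries that may collapse are treated as one vectorial object. After linearization, the weighted sums in which the contact force cancels satisfy a Neumann condition, the gap solves a thin obstacle problem, and the boundary errors are of higher order. We apply this idea to the edges $a$ and $b$. The barriers of \cite{FV} are not available for junctions, and we replace them by an energy comparison. The main new tool, in Section \ref{sec:sharp}, is a common complex parameter for all the sheets. It leads to a unique continuation principle for the gap.

We do not treat higher dimensions, volume constraints, or cylindrical cones that are not junctions in the above sense. We do not know whether nodes can accumulate at a point of $V$.

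\section{Preliminaries}\label{sec:prelim}
In Section \ref{ss:known} we list the facts on minimizers that we use. In Section \ref{ss:models} we define the excess and the model configurations, and in Section \ref{ss:planar} we prove two lemmas on planar partitions.

\subsection{Compactness and flat points}\label{ss:known}
\begin{itemize}
\item[(K1)] Minimizers satisfy $\F(E;B_r(X))\le Cr^2$ in balls of their domain. Every sequence of minimizers has a subsequence converging in $L^1_{\rm loc}$ to a minimizer, with weak$^*$ convergence of the energy measures. Blow-up limits are cones.
\item[(K2)] Suppose that minimizers converge, in an open set, to a single fluid or to two fluids separated by a plane. Then, on compact subsets, they eventually contain only these fluids, and their interfaces are minimal graphs converging smoothly.
\end{itemize}
Property (K1) is the standard consequence of lower semicontinuity \cite{AB}, cut-and-paste comparison and monotonicity. Property (K2) is the infiltration theorem \cite{W2,Le} combined with De Giorgi's regularity theorem.

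\subsection{Excess and models}\label{ss:models}
We fix a junction $p^0$ in $\R^2\times\{0\}$, oriented counterclockwise. The constants $c,C$ may depend on it and on $\sigma$. By $p$ we denote a junction close to $p^0$. When working with a single $p$, we rotate the coordinates to make it horizontal.

Let $\sigma_i=\sigma_{i,i+1}$ and $p_{i+1}-p_i=\sigma_i\n_i$. We write $\n_i=\tau_i^\perp$, where $\perp$ is the counterclockwise rotation by $\pi/2$. Then the $i$-th sheet of $K(p)$ is $\R_+\tau_i\times\R$, and $\sum_{i=1}^k\sigma_i\n_i=0$. On $\R^k$ we use the product $\langle u,v\rangle=\sum\sigma_iu_iv_i$. For $\xi\in\R^2$ we put $T\xi=(\xi\cdot\n_i)_{i=1}^k$, and $\T=T\R^2$.

If $p^0$ is critical, we put $\sigma_0=\sigma_{1l}$. We define the \emph{slack} $s\ge0$ and the unit vectors $\n_0=\tau_0^\perp$ by
\[
p_l-p_1=\sum_{1\le i<l}\sigma_i\n_i=(\sigma_0-s)\,\n_0 .
\]
Let $\omega^0\in\R^k$ have the components $\tau_0\cdot\n_i$ for $i<l$ and $0$ for $i\ge l$. Its projection $\omega$ onto $\T^\perp$ is not zero, since consecutive normals are independent. We put $g(v)=\langle v,\omega\rangle/|\omega|^2$, so that $g(T\xi+\gamma\omega^0)=\gamma$.

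Given $b\in\R^2$ and a \emph{gap} $\gamma\ge0$, let $a=b+\gamma\tau_0$ and
\[
\ell_i(x)=(p_i-p_1)\cdot(x-a)\quad(1\le i\le l),\qquad \ell_i(x)=(p_i-p_1)\cdot(x-b)\quad(l\le i\le k).
\]
The \emph{model} $M(p,b,\gamma)$ assigns to the fluid $i$ the set where $\ell_i$ is the largest. We regard it as a partition of $\R^2$ or of $\R^3$. Its planar interfaces are the rays $a+\R_+\tau_i$ for $1\le i<l$, the rays $b+\R_+\tau_i$ for $i\ge l$, and the segment $[b,a]$. The $i$-th ray lies in $\{x\cdot\n_i=v_i\}$, where $v=Tb+\gamma\omega^0$ is the vector of \emph{offsets}. The model is \emph{balanced} if $s\gamma=0$. If $p^0$ is stable, the models are the translates of $K(p)$, and all terms involving the strip are omitted.

Let $\nu_{ij}$ be the normal to $\Sigma_{ij}$ pointing into $E_i$, and let $\n_{ij}=(p_i-p_j)/|p_i-p_j|$. As in \cite{FHLS}, we measure the \emph{excess} by the defect in the calibration inequality:
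\[
\mu_p(E;U)=\sum_{i<j}\int_{\Sigma_{ij}\cap U}\big(\sigma_{ij}-(p_i-p_j)\cdot\nu_{ij}\big)
=\sum_{i<j}\int_{\Sigma_{ij}\cap U}\Big(\sigma_{ij}-|p_i-p_j|+\frac{|p_i-p_j|}2|\nu_{ij}-\n_{ij}|^2\Big).
\]
Since $\F-\mu_p=\operatorname{div}\sum p_i1_{E_i}$, minimizers of $\F$ also minimize $\mu_p$. We call \emph{active} the pairs $\{i,i+1\}$ and, if $p^0$ is critical, the pair $\{1,l\}$. The excess controls the area of all the other interfaces.

We use the same notation in the plane. By the coarea formula, the horizontal slices satisfy $\int\mu_p(E_y)\,dy\le\mu_p(E)$. Conversely, if the interfaces of $E_y$ move with normal velocity $\mathsf v$, the area formula gives
\begin{equation}\label{eq:sweep}
\mu_p(E)\le\int\Big(\mu_p(E_y)+C\int\mathsf v^2\,d\HH^1\Big)dy .
\end{equation}

\subsection{Planar partitions with small excess}\label{ss:planar}
Let $Q_\delta=\{x:x\cdot\tau_i<\delta\text{ for }1\le i\le k\}$ and $Q=Q_1$. A partition of $Q$ \emph{has offsets} $u\in\R^k$ if its trace on $\partial Q$ is that of $K(p)$ with the jumps moved to the points $z_i=\tau_i+u_i\n_i$.

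\begin{lemma}\label{lem:planar}
Let $A$ be a partition of $Q$ with offsets $u$ and excess $e$, where $|u|+e\le c$. There is a model $M$ with gap $\gamma=\HH^1(\Sigma_{1l})$ and offsets $v$ such that $|u-v|\le C\sqrt e$ and:
\begin{itemize}
\item[(i)] up to a set of length $Ce$, each interface of $A$ lies within distance $C\sqrt e$ of the corresponding interface of $M$;
\item[(ii)] up to a set of area $Ce$, each $A_i$ lies within distance $C\sqrt e$ of $M_i$. In particular, $|(A\triangle M)\cap Q|\le C\sqrt e$.
\end{itemize}
\end{lemma}

\begin{proof}
The energy of $A$ is $e$ plus a boundary term, so the total length is bounded and $\int|\nu_{ij}-\n_{ij}|\le C\sqrt e$. The inactive interfaces have length at most $Ce$. Put $\xi_i=z_i-\HH^1(\Sigma_{i,i+1})\tau_i$. The integral of the inner normal over $\partial^*A_{i+1}\cap Q$ is $(z_i-z_{i+1})^\perp$. Hence
\[
\xi_i-\xi_{i+1}=\gamma\tau_0\,1_{\{i+1=l\}}+O(\sqrt e)\qquad(1\le i<k).
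\]
Since $u_i=\xi_i\cdot\n_i$, the model with $b=\xi_k$ satisfies $|u-v|\le C\sqrt e$. Moreover, $|b|+\gamma\le C|v|$ is small.

We claim that for each ordered active pair $(i,j)$ there is $t\le C\sqrt e$ such that $G=A_i\cap\{\ell_j-\ell_i>t\}$ has perimeter at most $Ce$.

Let first $j=i\pm1$, and let $\tau$ be the direction of the ray between $M_i$ and $M_j$. Then $\tau\cdot\n_{ih}\ge0$ for all $h\le k$, $h\neq i$. So the inner normal $\nu$ of $A_i$ satisfies
\begin{equation}\label{eq:exit}
\int_{\partial^*A_i\cap Q}(\tau\cdot\nu)_-\le C\sqrt e .
\end{equation}
For $t>C\sqrt e$, the line $\{\ell_j-\ell_i=t\}$ avoids the trace of $A_i$ on $\partial Q$. Almost every such line that meets $A_i$ must therefore leave it at a point of $Q$ where $\tau\cdot\nu<0$. By \eqref{eq:exit} and the coarea formula, we can choose a generic $t\le C'\sqrt e$ whose line misses $A_i$. Then $\partial^*G\subset\partial^*A_i\cap Q$ up to a null set. Fix a unit vector $d_i$ inside the $i$-th sector of $K(p)$, so that $d_i\cdot\n_{ih}\ge c$ for $h\le k$, $h\ne i$. We obtain
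\[
0=\int_{\partial^*G}d_i\cdot\nu\ge\frac c2\,\HH^1(\partial^*G)-Ce,
\]
which is the claim.

If $i\le k$ and $i\notin\{1,l\}$, then $M_i$ is a wedge, and each ray bounds such a wedge. The case just treated thus gives (i) for the interfaces $\Sigma_{i,i+1}$. Consequently, in $\{\ell_l-\ell_1>C\sqrt e\}$ the boundary of $A_1$ consists of $\Sigma_{1l}$, up to length $Ce$. Since $\tau_0\cdot\n_0=0$, estimate \eqref{eq:exit} holds in this region with $\tau=\tau_0$. The same argument then proves the claim for $(1,l)$, and likewise for $(l,1)$. This completes (i). Finally, (ii) follows from the isoperimetric inequality applied to the sets $G$ and to $A_i$ for $i>k$.
\end{proof}

\begin{lemma}\label{lem:glue}
Let $A$ be as in Lemma \ref{lem:planar}. There are a model $M$, with $|u-v|\le C\sqrt e$ and $s\gamma\le e$, and a partition of $Q\times(0,1)$ with excess at most $Ce$ and the following traces: $M$ at $y=0$, $A$ at $y=1$, and offsets $yu+(1-y)v$ at height $y$.
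\end{lemma}

\begin{proof}
Extend $A$ to $\R^2$ by the rays $z_i+\R_+\tau_i$. Let $M(p,b,\gamma)$ be given by Lemma \ref{lem:planar}, and let $C_1$ be a large constant.

If $\gamma\le C_1\sqrt e$, we replace $\gamma$ by $0$ and take $yA+(1-y)b$ as the slice at height $y$. The normal velocity at the image of $x$ is $(x-b)\cdot\nu$. By Lemma \ref{lem:planar}(i), it is bounded by $C\sqrt e+C|\nu_{ij}-\n_{ij}|$ outside a set of length $Ce$. So \eqref{eq:sweep} gives the result.

Let now $\gamma>C_1\sqrt e$. From each point of the middle third of $[b,a]$, draw the broken line made of the two half-lines with directions $d_1$ and $d_l$. These lines stay at distance at least $c\gamma$ from the rays of $M$. Add to the exceptional set of Lemma \ref{lem:planar}(i) the points where $|\nu_{ij}-\n_{ij}|$ exceeds a small constant. Its length is still at most $Ce\ll\gamma$, so we can choose a generic broken line $\Lambda$ which misses it. All crossings of $\Lambda$, run in the direction of increasing $x\cdot \n_0$, lead from $A_1$ to $A_l$. There is therefore exactly one crossing point $x^*$, and $|(x^*-b)\cdot\n_0|\le C\sqrt e$.

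Cut $A$ along $\Lambda$. Map the piece containing $a$ by $x\mapsto yx+(1-y)a$, and the other piece by $x\mapsto yx+(1-y)b$. The two images of $\Lambda$ differ by $(1-y)\gamma\tau_0$. Fill the region between them with the fluids $1$ and $l$, separated by the segment joining the images of $x^*$. This segment has velocity $O(\sqrt e)$ and planar excess at most $s\gamma\le e$. The two pieces are estimated as in the first case.
\end{proof}

\section{Almost-optimal regularity}\label{sec:almost}
The analysis of the branching set requires a preliminary description of the interfaces, which we prove in this section. For a balanced model $M$ and a point $X$ of its edge $b$, we set
\[
\fl(E,M;X,r)=r^{-1}\mu_p(E;B_r(X))^{1/2}+r^{-3}|(E\triangle M)\cap B_r(X)| .
\]
The sheets and the strip are called \emph{faces}. We denote by $\nu_f$, $0\le f\le k$, the normal to $S_f$ that is close to $\n_f$.

\begin{proposition}\label{prop:structure}
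Let $0<\beta<1/2$, and let $E$ be a minimizer in $B_1$ with $\eps=\fl(E,K(p^0);0,1)$ sufficiently small. In $\{|x|,|y|<1/8\}$ the description of Theorem \ref{thm:main}(A) holds with $C^{1,\beta}$ in place of $C^{1,1/2}$, and
\[
\|\nu_f-\n_f(p^0)\|_{C^\beta(S_f)}\le C_\beta\,\eps .
\]
At every point of an edge, the tangent cone is unique and is the cone of a junction. The set $\B$ is closed, and on each interval of its complement the curves coincide or are disjoint. If $p^0$ is stable, then $a=b$ and one may take $\beta=1/2$.
\end{proposition}

A height $y$ is called \emph{open} if $a(y)\neq b(y)$, and \emph{closed} otherwise. Since the tangent cones are junctions, we have $\sum_{i=1}^k\sigma_i\nu_i=0$ on the edge at closed heights. At open heights,
\begin{equation}\label{eq:young}
\sum_{1\le i<l}\sigma_i\nu_i=\sigma_0\nu_0\quad\text{on }a,\qquad \sum_{i\ge l}\sigma_i\nu_i=-\sigma_0\nu_0\quad\text{on }b .
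\end{equation}
The proposition follows from an improvement of flatness (Section \ref{ss:iof}) and from a Schauder estimate which is uniform in the width of the strip (Section \ref{ss:schauder}).

\subsection{Improvement of flatness}\label{ss:iof}
\begin{theorem}\label{thm:iof}
There is $C_0$ such that, for every small $\rho>0$, there is $\bar\eps>0$ with the following property. Let $E$ be a minimizer and let $M=M(p,0,\gamma)$ be balanced. Suppose that $\fl(E,M;0,1)\le\eps$, where $0<\eps\le\bar\eps$ and $\gamma\le\bar\eps$. Then there are a balanced model $M'$ and a point $X'\in\{y=0\}$ of its edge $b'$ such that $|p'-p|+|X'|+|\gamma'-\gamma|\le C_0\eps$ and
\[
\fl(E,M';X',\rho)\le\eps':=C_0\min\big\{\eps,\ \rho^{1/2}\eps+(\gamma')^{1/3}\eps^{2/3}\big\}.
\]
If $p^0$ is stable, the same holds with $\eps'=C_0\rho\,\eps$.
\end{theorem}

We argue by contradiction and consider sequences $E^n$ and $M^n=M(p^n,0,\gamma_n)$ with $\eps_n,\gamma_n\to0$. After a rotation and a fixed dilation, $p^n$ is horizontal and the flatness bound holds in a ball containing $Q_3\times(-3,3)$. Along a subsequence, $p^n$ converges and the limits
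\[
\kappa=\lim s_n/\eps_n,\qquad g_*=\lim\gamma_n/\eps_n
\]
exist in $[0,\infty]$. At most one of them is nonzero. In the stable case we put $\kappa=\infty$. The cases $\kappa=\infty$ and $\kappa<\infty$ correspond to the coincidence and the branching regimes of \cite{FV}. We define
\[
\K=\{T\xi+t\omega^0:\xi\in\R^2,\ t\ge-g_*\}\quad\text{if }\kappa<\infty,\qquad \K=\T\quad\text{if }\kappa=\infty .
\]
The sets $\K_n$ are defined in the same way from $p^n$ and $\gamma_n/\eps_n$. We omit the index $n$ from $\tau_i,\n_i,T,\omega^0$, and we write $\mu_n=\mu_{p^n}(E^n;\cdot)$. In the rest of Section \ref{ss:iof}, $o(1)$ denotes a quantity which vanishes when first $n\to\infty$ and then $\delta\to0$.

\subsubsection{Compactness}
Fix $\delta>0$. By (K2), for large $n$ the interface of $E^n$ outside $Q_\delta\times\R$ consists of the minimal graphs $\{(r\tau_i+u_i^n(r,y)\n_i,\,y)\}$. By interior estimates, a subsequence of
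\[
h^n=(u^n-\gamma_n\omega^0)/\eps_n
\]
converges smoothly, locally in $\{r>0\}$, to a harmonic map $h$ with values in $\R^k$. The flatness bound gives $\|h\|_{H^1((0,2)\times(-2,2))}\le C$.

\begin{lemma}\label{lem:compact}
We have $h(0,y)\in\K$ for a.e.\ $y$. For every interval $I\subset(-2,2)$,
\begin{align}
\eps_n^{-1}|(E^n\triangle M^n)\cap(Q_\delta\times I)|&=o(1),\label{eq:vol}\\
\eps_n^{-1}\HH^2(\Sigma_{1l}\cap(Q_\delta\times I))&=\int_I\big(g_*+g(h(0,y))\big)\,dy+o(1)\qquad\text{if }g_*<\infty.\label{eq:area}
\end{align}
\end{lemma}

\begin{proof}
Let $e(y)$ be the excess of the slice $E^n_y$ in $Q_\delta$, so that $\int e\le C\eps_n^2$. The heights with $e(y)>c\delta$ have measure at most $C\eps_n^2/\delta$, and every slice has length at most $C(\delta+e(y))$. These heights contribute nothing in the limit.

At the other heights, the rescaled Lemma \ref{lem:planar} gives a model with gap $\gamma(y)$ and offsets $v(y)$ such that $|u^n(\delta,y)-v(y)|\le C\sqrt{\delta e(y)}$. If $\kappa<\infty$, then $(v(y)-\gamma_n\omega^0)/\eps_n\in\K_n$. If $\kappa=\infty$, the same holds up to an error which vanishes in $L^1$, because $s_n\gamma(y)\le e(y)$. Hence $\int\dist(h(\delta,y),\K)\,dy\le C\sqrt\delta$, which proves the first claim.

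In $Q_\delta$, each of these slices differs from $M^n$ by an area at most $C\delta(\eps_n|h^n(\delta,y)|+\sqrt{\delta e(y)})$. This gives \eqref{eq:vol}. Finally, $\gamma(y)=g(v(y))$ is the length of the slice of $\Sigma_{1l}$. The area of $\Sigma_{1l}$ differs from the integral of these lengths by at most $\int(\nu\cdot e_3)^2\le C\eps_n^2$, and \eqref{eq:area} follows.
\end{proof}

\subsubsection{Limit problem}
Let $U=[0,1)\times(-1,1)$. If $\kappa<\infty$, we put
\[
J(w)=\frac12\int_U|\nabla w|^2+\kappa\int_{-1}^1g(w(0,y))\,dy,\qquad \mu_n'=\mu_n-s_n\HH^2|_{\Sigma_{1l}}\ge0 .
\]
If $\kappa=\infty$, we drop the last term in both definitions.

\begin{lemma}\label{lem:limit}
The map $h$ minimizes $J$ among the maps $w\in H^1$ with $w(0,\cdot)\in\K$ and $w-h$ compactly supported in $U$. Moreover,
\begin{equation}\label{eq:noconc}
\eps_n^{-2}\mu_n'(Q_\delta\times(-1,1))=o(1),\qquad \|h\|_{C^{1,1/2}([0,1/2]\times[-1/2,1/2])}\le C .
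\end{equation}
\end{lemma}

\begin{proof}
Let $w$ be a competitor, extended by $h$ outside $U$. After a regularization which preserves the trace, we may assume that $w$ is smooth in $\{r>0\}$. We let $\delta\to0$ along a sequence for which $\delta\int|\partial_yw(\delta,y)|^2dy\to0$.

Choose generic heights $y^+\in(5/4,3/2)$ and $y^-\in(-3/2,-5/4)$, depending on $n$ and $\delta$, with $e(y^\pm)\le C\eps_n^2$. In $Q_\delta$, the rescaled Lemma \ref{lem:glue} joins the slice at $y^\pm$ to a model with offsets $v^\pm$ at height $y^\pm\mp\delta$. The excess of this piece is at most $C\delta\eps_n^2$. Let $\pi_n$ be the projection onto $\K_n$, and define $\zeta$ on $[y^-,y^+]$ by
\[
\zeta=\pi_n w(\delta,\cdot)\ \text{ on }[y^-+2\delta,y^+-2\delta],\qquad \zeta(y^\pm\mp\delta)=\frac{v^\pm-\gamma_n\omega^0}{\eps_n},\qquad\zeta(y^\pm)=h^n(\delta,y^\pm),
\]
with affine interpolation in between. Put $w^n=w+h^n-h$ and $\psi=\zeta-w^n(\delta,\cdot)$, so that $\psi(y^\pm)=0$.

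On the middle interval, $|\psi|\le|w(\delta,y)-w(0,y)|$ in the limit $n\to\infty$. On each end interval $I^\pm$ of length $2\delta$, in the same limit, $|\psi|+\delta|\zeta'|\le C\sqrt\delta+C\int_{I^\pm}|\partial_yw(\delta,\cdot)|$. Therefore
\begin{equation}\label{eq:psi}
\limsup_{n\to\infty}\int\Big(\frac{|\psi|^2}\delta+\delta|\psi'|^2+\delta|\zeta'|^2\Big)\le C\delta+C\delta\int|\partial_yw(\delta,\cdot)|^2+C\int_{\{r<\delta\}}|\nabla w|^2=o(1).
\end{equation}

We now complete the competitor in $Q\times(y^-,y^+)$. In $Q_\delta\times(y^-+\delta,y^+-\delta)$ we use the models with offsets $\gamma_n\omega^0+\eps_n\zeta(y)$. Outside $Q_\delta$ we use the graphs of
\[
\gamma_n\omega^0+\eps_n\big(w^n+(2-r/\delta)_+\psi\big).
\]
All the traces match. By \eqref{eq:psi}, the graphs have excess $\eps_n^2(\frac12\int|\nabla w|^2+o(1))$. By \eqref{eq:sweep} and \eqref{eq:psi}, the models have excess at most $s_n\eps_n\int g(\zeta)+\eps_n^2o(1)$. If $\kappa=\infty$, then $g(\zeta)$ vanishes except on the end intervals, where $s_n\eps_ng(\zeta)\le C\eps_n^2$, so the first term is negligible.

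We compare with $E^n$. The contributions of $\{|y|>1\}$ cancel, by smooth convergence and, when $0<\kappa<\infty$, by \eqref{eq:area}. Using \eqref{eq:area} also on $(-1,1)$, we find
\[
J(h)+\eps_n^{-2}\mu_n'(Q_\delta\times(-1,1))\le J(w)+o(1).
\]
This proves the minimality and, for $w=h$, the first part of \eqref{eq:noconc}.

The functional $J$ splits orthogonally. The component of $h$ in $\T$ has zero Neumann data, and the component orthogonal to $\T+\R\omega$ has zero Dirichlet data. The function $g(h)$ has zero Dirichlet data if $\kappa=\infty$, and zero Neumann data if $g_*=\infty$. Otherwise, $G=g_*+g(h)-\kappa r/|\omega|^2$ is harmonic and satisfies
\begin{equation}\label{eq:signorini}
G\ge0,\qquad\partial_rG\le0,\qquad G\,\partial_rG=0\qquad\text{on }\{r=0\}.
\end{equation}
For this thin obstacle problem, the local $C^{1,1/2}$ norm up to $\{r=0\}$ is bounded by the $L^2$ norm \cite{AC}, hence by $C(1+g_*+\kappa)$. By interpolation, $\|g(h)\|_{C^1}\le C(1+g_*+\kappa)^\vartheta$ on $\frac34U$, for some $\vartheta<1$. If $g_*$ is large, it follows that $G>0$, and $g(h)$ has zero Neumann data. If $\kappa$ is large, then $\partial_rG<0$, and $g(h)$ has zero Dirichlet data. The bound in \eqref{eq:noconc} is therefore uniform.
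\end{proof}

\subsubsection{Improvement}
\begin{proof}[Proof of Theorem \ref{thm:iof}]
Write $h(0)=T\xi+g_0\omega^0$, $\partial_yh(0)=T\xi'+g_1\omega^0$ and $\theta=\partial_rh(0)\in\T^\perp$. Put $G_0=g_*+g_0$. If $\kappa=\infty$, then $g_0=g_1=0$. In general, $g_*+g(h(0,y))\ge0$ and \eqref{eq:noconc} give
\begin{equation}\label{eq:g1}
|g_1|\le C\min\{1,G_0^{1/3}\}.
\end{equation}
If $\kappa<\infty$, then $\kappa'=\kappa-\langle\theta,\omega\rangle$ is nonnegative, and it vanishes when $G_0>0$.

As a function of the $k$ angles of the vectors $\tau_i$, the map $\sum\sigma_i\tau_i$ is a submersion whose differential has kernel $\T^\perp$. On this kernel, the slack has differential $-\langle\cdot,\omega\rangle\neq0$. We can thus rotate each $\tau_i$ by $\eps_n\theta_i+o(\eps_n)$ and obtain a junction. If $\kappa<\infty$, we can also arrange that its slack is $s'=\eps_n\kappa'$. If $\kappa=\infty$, then $0\le s'\le2s_n$.

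Next we tilt the axis to the direction $(\eps_n\xi',1)$ and move $b$ to $\eps_n\xi$. We take $\gamma'=\gamma_n+\eps_ng_0$ if $G_0>0$, and $\gamma'=0$ otherwise. The resulting model $M'$ is balanced. Since $\gamma_n\to0$, its sheets are the graphs of $\gamma_n\omega^0+\eps_n\bar h+o(\eps_n)$, where $\bar h=h(0)+r\theta+yT\xi'$.

In $B_{2\rho}$ we have $|\nabla(h-\bar h)|+\rho^{-1}|h-\bar h|\le C(\rho^{1/2}+|g_1|)$. This controls the flatness outside $Q_\delta\times\R$. Inside, the volume term is $\eps_no(1)$ by \eqref{eq:vol}, and the total area is at most $C\delta$ by (K1). By \eqref{eq:area} and \eqref{eq:noconc}, the excess with respect to $p'$ in $Q_\delta\times(-2\rho,2\rho)$ is thus at most
\[
\eps_n^2\Big(\kappa'\int_{-2\rho}^{2\rho}G(0,y)\,dy+o(1)\Big),
\]
where the first term is present only if $\kappa<\infty$ and $\kappa'>0$. In that case $G(0,y)\le C|y|^{3/2}$. Moreover, either $G(0,\cdot)$ vanishes on $(-2\rho,2\rho)$, or $\partial_rG$ vanishes at one of its points and $\kappa'\le C\rho^{1/2}$. So this term is at most $C\rho^3$.

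Let $X'$ be the point of the new edge in the original plane $\{y=0\}$. Then $|X'|\le C\eps_n$ and
\[
\limsup_{n\to\infty}\eps_n^{-1}\fl(E^n,M';X',\rho)\le C(\rho^{1/2}+|g_1|).
\]
Since $\gamma'/\eps_n\to G_0$, estimate \eqref{eq:g1} gives a contradiction if $C_0$ is large. In the stable case $h$ is smooth up to $\{r=0\}$, so $\rho^{1/2}$ can be replaced by $\rho$.
\end{proof}

\subsection{A Schauder estimate}\label{ss:schauder}
The next lemma is proved by Simon's scaling method \cite{S2}.

\begin{lemma}\label{lem:schauder}
There are $\eta_0,C>0$ with the following property. Suppose that $E$ consists of faces and edges as in Proposition \ref{prop:structure}, with $|\nu_f-\n_f(p^0)|\le\eta_0$. Let $B_\delta(X)$ be a ball in which all tangent junctions are stable and the faces are locally $C^{1,1/2}$ up to their edges. If $\bar\nu_0,\dots,\bar\nu_k$ are constant vectors satisfying both identities in \eqref{eq:young}, then in $B_{\delta/2}(X)$
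\[
\sup|\nu_f-\bar\nu_f|+\delta^{1/2}[\nu_f]_{1/2}\le\frac C\delta\Big(\sum_{f'}\int_{S_{f'}\cap B_\delta(X)}|\nu_{f'}-\bar\nu_{f'}|^2\Big)^{1/2}.
\]
\end{lemma}

\begin{proof}
Take $\delta=1$. Let $D$ be the square root on the right, and let $d$ be the distance to the boundary of the ball. Define
\[
S=\sup\Big\{d(Y)^{3/2}\frac{|\nu_f(Y)-\nu_f(Y')|}{|Y-Y'|^{1/2}}:\ 0\le f\le k,\ Y,Y'\in S_f,\ |Y-Y'|\le d(Y)/2\Big\}.
\]
After shrinking the ball slightly, $S$ is finite. For small $\theta>0$ we have
\begin{equation}\label{eq:interp}
d(Y)|\nu_f(Y)-\bar\nu_f|\le C\theta^{1/2}S+CD/\theta .
\end{equation}
This follows by averaging over $S_f\cap B_{\theta d(Y)}(Y)$, unless $Y$ lies on the strip within distance $\theta d(Y)$ of an edge. In that case we move to the edge and use \eqref{eq:young}. It thus suffices to prove $S\le CD$.

Suppose that $\eta_0\to0$ and $D/S\to0$ along a sequence. Take an almost extremal pair $Y,Y'$, and put $A=|\nu_f(Y)-\nu_f(Y')|\to0$. By \eqref{eq:interp}, $|Y-Y'|/d(Y)\to0$. We rescale so that $Y=0$ and $|Y'|=1$. Then $[\nu_f]_{1/2}\le CA$ for every face, on balls which exhaust $\R^3$. The edges which stay at bounded distance converge to vertical lines. On each face which stays at bounded distance, let $V_f$ be $\nu_f/A$ minus its value at a base point. If the face does not collapse, then $V_f\to-\nabla w_f$. Here $w_f$ is harmonic on a plane, a half-plane or a strip, and $[\nabla w_f]_{1/2}\le C$.

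Consider a limit line. On the adjacent faces, let $r$ be the distance to it, let $\tau_f$ point away from it, and orient the normals as $\tau_f^\perp$. We claim that, for some subspace $\mathcal V$,
\begin{equation}\label{eq:bc}
\partial_yw\in\mathcal V+\text{const},\qquad\partial_rw\in\mathcal V^\perp+\text{const}\qquad\text{on the line}.
\end{equation}
Suppose that the line is the limit of a single edge $a$, and let $\alpha=\lim(a'-a'(0))/A$. The identity $\nu_f\cdot(a',1)=0$ gives $\partial_yw_f=\alpha\cdot\tau_f^\perp+\text{const}$. The balance of the normals shows that $\sum\sigma_f\partial_rw_f\,\tau_f$ is constant. So \eqref{eq:bc} holds with $\mathcal V=\{(\xi\cdot\tau_f^\perp)_f:\xi\in\R^2\}$.

Suppose instead that the strip collapses. Then $V_0$ has the same limit on both edges, and this limit is orthogonal to $\n_0$. Hence $(\alpha_a-\alpha_b)\cdot\n_0$ is constant, where $\alpha_a,\alpha_b$ are the limits just defined for the two edges. The sum of the identities \eqref{eq:young} shows that $\sum_{i=1}^k\sigma_i\partial_rw_i\,\tau_i$ is constant. The $\n_0$-component of the first shows that $\langle\partial_rw,\omega^0\rangle$ is constant. So \eqref{eq:bc} holds with $\mathcal V=\T+\R\omega^0$.

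The second differences $z=w(\cdot,y+t)-2w+w(\cdot,y-t)$ are bounded and harmonic. On each line, $z\in\mathcal V$ and $\partial_rz\in\mathcal V^\perp$. Therefore $\sum\sigma_f\int\chi^2|\nabla z_f|^2\le4\sum\sigma_f\int z_f^2|\nabla\chi|^2$ for every cutoff $\chi$, and a logarithmic cutoff gives $\nabla z=0$. Thus $\nabla w_f$ is affine in $y$. It is then independent of $y$ by its growth, and constant by harmonicity. On a collapsing strip, the limit of $V_0$ is constant by \eqref{eq:young}. This contradicts $|V_f(Y)-V_f(Y')|=1$.
\end{proof}

\subsection{Proof of the almost-optimal regularity}
\begin{proof}[Proof of Proposition \ref{prop:structure}]
\emph{Step 1. Iteration.} Fix $|y|<1/2$. We apply Theorem \ref{thm:iof} repeatedly, starting from $K(p^0)$ in $B_{1/2}((0,y))$. This gives models at the scales $r_j=\rho^j/2$, with centers at height $y$, gaps $t_jr_j$ and flatness bounds $\eps_j$. Initially $t_0=0$ and $\eps_0\le C\eps$. We stop as soon as $t_j>\bar\eps$, and we may assume $\bar\eps\ll\rho^2$. Put $\eta=1/(2C_0)$. By Young's inequality,
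\[
|\rho t_{j+1}-t_j|\le C_0\eps_j,\qquad\eps_{j+1}\le C_0\eps_j,\qquad\eps_{j+1}\le C\rho^{1/2}\eps_j+\tfrac\eta2t_{j+1}.
\]
Call the step $j$ \emph{detached} if $\eps_j\le\eta t_j$. For small $\rho$ we deduce:
\begin{itemize}
\item if $j+1$ is not detached, then $\eps_{j+1}\le\rho^\beta\eps_j$;
\item if $j$ is detached, then $t_{j+1}\ge t_j/(2\rho)$ and $\eps_{j+1}/t_{j+1}\le\frac12\eps_j/t_j$.
\end{itemize}
So either no step is detached, or all steps from some $j_0$ on are detached and the iteration stops. In the latter case, $\eps_{j_0+i}\le\min\{C_0^{i+1}\eps_0,2^{-i}\}$. In both cases $\sum\eps_j\to0$ as $\eps\to0$, uniformly in $y$. Hence the junctions stay close to $p^0$, and every step is justified. If $p^0$ is stable, no step is detached and we may take $\beta=1/2$.

\emph{Step 2. Closed heights.} If the iteration never stops, the centers converge to a point $X_y=(a(y),y)$, and the junctions to a junction $p(y)$. We set $b(y)=a(y)$. For $r\le1/4$,
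\begin{equation}\label{eq:decay}
\sum_{i<j}\int_{\Sigma_{ij}\cap B_r(X_y)}|\nu_{ij}-\n_{ij}(p(y))|^2\le C\eps^2r^{2+2\beta}.
\end{equation}
Moreover, $E$ differs from $X_y+K(p(y))$ in $B_r(X_y)$ by a volume at most $C\eps r^{3+\beta}$. We apply (K2) and interior estimates outside a narrow cone around the axis of this junction. There the interface consists of $k$ graphs over its sheets, with gradient $O(\eps r^\beta)$ and Hessian $O(\eps r^{\beta-1})$ at distance $r$ from $X_y$. In particular, the slice at height $y$ consists of $k$ arcs issuing from $a(y)$.

Let $y,y'$ be two such heights, and compare their cones at the scale $r=|X_y-X_{y'}|$. Their normals differ by $O(\eps r^\beta)$, and $X_{y'}$ lies within $O(\eps r^{1+\beta})$ of the axis through $X_y$. When $p^0$ is stable, all heights are of this type, and these estimates prove the proposition.

\emph{Step 3. Open heights.} The two cones at the edges of $M(p^0,0,1)$ come from stable junctions. Indeed, for the edge $a$ we keep $p^0_1,\dots,p^0_l$. We move $p^0_{l+1},\dots,p^0_k$ by the same small fraction towards the points that divide $[p^0_l,p^0_1]$ in proportion to $\sigma_l,\dots,\sigma_k$. This strictly shortens each of these sides. The edge $b$ is treated in the same way.

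If the iteration stops, then $\bar\eps<t_j\le2\bar\eps/\rho$ at the last step, while $\eps_j$ is as small as we wish. By (K1), the stable case of the proposition applies around both edges of the last model, in balls of radius $c\bar\eps r_j$. On the rest of the slice we use (K2) at the scales $r_j,r_{j-1},\dots,1/2$. So the slice is a tree with two distinct vertices $a(y),b(y)$, arranged as in the model. Near it, the faces are $C^{1,1/2}$ and their normals are close to $\n_f(p^0)$.

The open heights therefore form an open set. The same holds for the closed heights at which $p(y)$ is stable, by the stable case applied to $p(y)$. This proves the claims on $\B$. By Step 2, both $a$ and $b$ are differentiable at each closed height, and tangent to the axis of $p(y)$. Hence at every height $(a',1)\perp\nu_1,\nu_2$ and $(b',1)\perp\nu_{k-1},\nu_k$.

\emph{Step 4. H\"older estimate.} Let $X\in S_f$, and let $X_y$, $y\in\B$, be a nearest point of this form, at distance $\delta>0$. Lemma \ref{lem:schauder} and \eqref{eq:decay} give
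\[
|\nu_f-\n_f(p(y))|\le C\eps\delta^\beta,\qquad[\nu_f]_{1/2}\le C\eps\delta^{\beta-1/2}\qquad\text{in }B_{\delta/2}(X).
\]
If $\delta>1/16$ or $\B=\emptyset$, we use instead $p^0$ and a ball of fixed radius. Together with the comparison of cones in Step 2, this gives the $C^\beta$ bound for the normals, and hence for $a'$ and $b'$.
\end{proof}

\begin{remark}\label{rem:half}
Step 4 works equally for $\beta=1/2$. In particular, if $y$ is isolated in $\B$ and the left side of \eqref{eq:decay} is $O(r^3)$, then the faces and the edges are $C^{1,1/2}$ near $X_y$.
\end{remark}

\section{Sharp regularity and the branching set}\label{sec:sharp}
In this section we prove Theorem \ref{thm:main}. By (K1) and a dilation, we may assume that Proposition \ref{prop:structure} applies with $\beta=1/3$ and with $\eps$ as small as we wish. We proceed as follows.
\begin{itemize}
\item[(i)] In Section \ref{ss:gauss} we build an almost holomorphic function $W$. On the boundary, its real part measures the slack and its imaginary part measures the angle between the edges.
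\item[(ii)] In Section \ref{ss:strip} we estimate the error caused by the bending of the strip.
\item[(iii)] In Section \ref{ss:carleman} we prove a Carleman estimate for $W^2$, which is almost real on the boundary.
\item[(iv)] In Section \ref{ss:proof} we show that, at a point of $\B$, the function $W^2$ either has a leading term $cz^n$ or vanishes on an interval.
\end{itemize}
Squaring a complex gradient to remove the alternative in \eqref{eq:signorini} goes back to Lewy \cite{Lw}; see also \cite{DSV2}. The use of Cauchy integrals with the weights $z^{-n}$ is due to Carleman \cite{Ca} and to Hartman and Wintner \cite{HW}.

\subsection{A common parameter for the sheets}\label{ss:gauss}
We give each sheet the complex structure $t\mapsto\nu\times t$, and the sphere $\mathbb S^2$ the complex structure $v\mapsto v\times\nu$. Since the sheets are minimal, their Gauss maps are holomorphic. Let $\bn(y)\in(\mathbb S^2)^k$ collect the normals of the $k$ sheets at their edge points of height $y$. We define
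\[
\gamma(y)=|a(y)-b(y)|,\qquad\Delta(y)=\sup\big\{|\nu_0(x,y)-\nu_0(a(y),y)|:(x,y)\in S_0\big\},
\]
with $\Delta=0$ at closed heights. Then $\Delta\le C\eps\gamma^\beta$. Near $\n^0=(\n_i(p^0))_{i=1}^k$, consider the set
\[
\LL=\Big\{\bn\in(\mathbb S^2)^k:\ \sum\sigma_i\nu_i=0,\ \ \nu_1,\dots,\nu_k\text{ span a plane}\Big\}.
\]

\begin{lemma}\label{lem:chart}
There is a holomorphic chart $(Z,W)\in\C^{k-1}\times\C$ near $\n^0$ in which $\LL=\R^k$, and which has the following properties. Write $Z(y),W(y)$ for the coordinates of $\bn(y)$, and put $\Theta(y)=|W(y)|+\Delta(y)$.
\begin{itemize}
\item[(i)] At closed heights, $W(y)\ge0$ is the slack of the tangent junction. At open heights, $|\re W|\le C(\Theta^2+\Delta)$.
\item[(ii)] $|\im Z|+\dist(\bn(y),\LL)\le C\Theta$.
\item[(iii)] $(a-b)'=-V(y)\im W+O(\Delta)$, where $V$ is $C^\beta$ and close to $|\omega|^{-2}\tau_0$.
\end{itemize}
\end{lemma}

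\begin{proof}
At a point $(\n_i)$ of $\LL$, rotated so as to be horizontal, we identify the tangent vector $(\theta_i\tau_i+v_ie_3)_i$ with $\theta+\mathrm iv\in\C^k$. This identification is complex linear. The set $\LL$ is a real analytic manifold with tangent space $\T^\perp+\mathrm i\T$, so it is totally real of dimension $k$. Real analytic coordinates on $\LL$ thus extend to a holomorphic chart. As the last coordinate we take $s=\sigma_0-|\sum_{1\le i<l}\sigma_i\nu_i|$. At the points of $\LL_0=\LL\cap\{s=0\}$, its extension satisfies
\begin{equation}\label{eq:dW}
dW(\theta+\mathrm iv)=\langle\theta,\omega\rangle+\mathrm i\langle v,\omega\rangle .
\end{equation}

Let $\LL'$ be defined by the following conditions: $\sum\sigma_i\nu_i=0$; $|\sum_{1\le i<l}\sigma_i\nu_i|=\sigma_0$; and each of the families $\nu_1,\dots,\nu_{l-1}$ and $\nu_l,\dots,\nu_k$ spans a plane. These are $k$ equations. Along $\LL_0$ their linearizations are independent, and read
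\[
\theta\perp\T+\R\omega,\qquad v\in\T+\R\omega .
\]
Hence $\LL'$ is a manifold containing $\LL_0$ as a hypersurface. By \eqref{eq:dW}, $\im W$ is a defining function for this hypersurface, and $\re W$ vanishes on it to second order. So $|\re W|\le C|W|^2$ and $|\im Z|\le C|W|$ on $\LL'$. At closed heights, $\bn(y)\in\LL$. At open heights, \eqref{eq:young} gives $\dist(\bn(y),\LL')\le C\Delta(y)$. This proves (i) and (ii).

Finally, $(a-b)'$ is a smooth function of $\bn(y)$ which vanishes on $\LL$. On $\LL'$ it is therefore a smooth multiple of $\im W$. In the direction $v=T\xi+t\omega^0$ at $\n^0$, its derivative is $-t\tau_0$, while that of $\im W$ is $t|\omega|^2$. This proves (iii).
\end{proof}

In particular,
\begin{equation}\label{eq:bdry}
|\gamma'|\le C\Theta,\qquad|\im W^2|\le C\Theta(\Theta^2+\Delta),\qquad\Theta(y)\le C\dist(y,\B)^\beta .
\end{equation}
The Gauss maps are defined on different surfaces, whose conformal parameters do not agree along the edges. We bring them to a single domain by following a holomorphic vector field on the product of the sheets. For a single analytic edge, this is Bj\"orling's parametrization.

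\begin{lemma}\label{lem:param}
For small $r_0$ there are maps $\varphi_i:\{z=y+\mathrm ir:|y|<2r_0,\ 0\le r<2r_0\}\to S_i$ with the following properties. Each is bi-Lipschitz onto a relative neighborhood of a piece of the edge, and $\varphi_i(y)$ is the edge point of height $y$. The coordinates $Y(z)=(Z(z),W(z))$ of $(\nu_i(\varphi_i(z)))_{i=1}^k$ are $C^\beta$, locally Lipschitz in $\{r>0\}$, and satisfy
\begin{equation}\label{eq:dbar}
|\bar\partial Y(y+\mathrm ir)|\le Cr^{\beta-1}\dist(\bn(y),\LL)\le Cr^{\beta-1}\Theta(y).
\end{equation}
\end{lemma}

\begin{proof}
The height is harmonic on $S_i$. So the formula $d\zeta_i(t)=t\cdot e_3-\mathrm i(\nu_i\times t)\cdot e_3$ defines a holomorphic coordinate $\zeta_i$ on $S_i$. It is $C^1$-close to $y+\mathrm i\,x\cdot\tau_i$, and identifies $S_i$ with a region $\Omega_i$ above a graph of small slope. Since $\nu_i$ is holomorphic and $C^\beta$, we have $|\nu_i'(\zeta)|\le C\dist(\zeta,\partial\Omega_i)^{\beta-1}$.

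For $\bn\in\LL$, let $t(\bn)$ be the vector orthogonal to all the $\nu_i$ with third component $1$. The functions $f_i(\bn)=1-\mathrm i(\nu_i\times t(\bn))\cdot e_3$ are real analytic on $\LL$, and we extend them holomorphically. Then
\[
F(\zeta_1,\dots,\zeta_k)=f\big(\nu_1(\zeta_1),\dots,\nu_k(\zeta_k)\big)
\]
is holomorphic on $\prod\Omega_i$, of class $C^\beta$ up to the boundary, and close to $\mathbf 1=(1,\dots,1)$. Let $\Gamma(y)\in\C^k$ collect the coordinates of the edge points of height $y$. The derivative $\Gamma'(y)$ is a smooth function of $\bn(y)$ which equals $f$ on $\LL$. Hence $|\Gamma'-F(\Gamma)|\le C\dist(\bn(y),\LL)$.

For $\eta>0$, solve $\partial_r\varphi=\mathrm iF(\varphi)$ with $\varphi(y,0)=\Gamma(y)+\mathrm i\eta\mathbf 1$. Then $\dist(\varphi_i,\partial\Omega_i)\ge r/2$, so $|DF(\varphi)|\le Cr^{\beta-1}$, which is integrable in $r$. Since $DF$ is complex linear, the function $2\bar\partial\varphi=\partial_y\varphi-F(\varphi)$ solves
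\[
\partial_r(\bar\partial\varphi)=\mathrm i\,DF(\varphi)\,\bar\partial\varphi .
\]
Gronwall's inequality gives $|\bar\partial\varphi|\le C\dist(\bn(y),\LL)+C\eta^\beta$. In particular, the differential of each $\varphi_i$ is uniformly close to the identity. We let $\eta\to0$ along a subsequence, and \eqref{eq:dbar} follows from the chain rule.
\end{proof}

\begin{remark}\label{rem:analytic}
Suppose that $\bn(y)\in\LL$ on an interval. Then $Y$ is holomorphic above it and real on it. By reflection, $\bn$ and the edge are analytic there. This argument uses only a chart in which $\LL=\R^k$, so it also applies to the edge near any stable junction (compare \cite{KNS}).
\end{remark}

We will use the following estimate. For $f$ defined on the upper half-plane, let $f^*(y)=\sup_{r>0}|f(y+\mathrm ir)|$. Given compactly supported data $f_0$ (real) and $f_1$, the function
\[
f(z)=\frac1\pi\int_\R\frac{f_0(t)}{t-z}\,dt-\frac1\pi\iint_{\{\im\zeta>0\}}\Big(\frac{f_1(\zeta)}{\zeta-z}+\frac{\overline{f_1(\zeta)}}{\bar\zeta-z}\Big)
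\]
solves $\bar\partial f=f_1$, with $\im f=f_0$ on $\R$. Every compactly supported solution has this form. The maximal Poisson and conjugate Poisson integrals are bounded on $L^q(\R)$ for $1<q<\infty$ \cite{St}. Applying this on each horizontal line, together with Minkowski's inequality, we get
\begin{equation}\label{eq:cauchy}
\|f^*\|_{L^q}\le C_q\Big(\|f_0\|_{L^q}+\int_0^\infty\|f_1(\cdot+\mathrm ir)\|_{L^q}\,dr\Big).
\end{equation}

\subsection{The bending of the strip}\label{ss:strip}
The bound $\Delta\le C\gamma^\beta$ is sublinear in $\gamma$, and so cannot give unique continuation. The next lemma replaces it by a linear one. By $\lambda I$ we denote the concentric dilation of an interval $I$.

\begin{lemma}\label{lem:strip}
Let $I$ be an interval of length $d$ with $3I\subset(-2r_0,2r_0)$. Let $L\ge4$ satisfy $L\sup_{3I}|\gamma'|\le1/2$. Then
\[
\|\Delta\|_{L^4(I)}\le CLd^{\beta-1}\|\gamma\|_{L^4(I)}+CL^{-1/2}\|\Theta\|_{L^4(3I)} .
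\]
\end{lemma}

\begin{proof}
On $3I\times(0,d)$ write $Y=Y_0+Y_1$. Here $Y_1$ is given by the above formula, with data $\im Y$ and $\bar\partial Y$ restricted to this rectangle. By Lemma \ref{lem:chart}(ii), \eqref{eq:dbar} and \eqref{eq:cauchy}, the function $\Xi=(Y_1^*+\Theta)1_{3I}$ satisfies $\|\Xi\|_{L^4}\le C\|\Theta\|_{L^4(3I)}$. The map $Y_0$ is holomorphic and real on $3I$, so it extends by reflection. Since $Y$ is $C^\beta$, Cauchy's estimates give
\begin{equation}\label{eq:Y0}
|Y_0'|\le Cd^{\beta-1}+Cd^{-2}\int_{3I}\Xi\qquad\text{on }2I\times[0,d/2].
\end{equation}

Let $y\in I$ be an open height, and put $\delta=L\gamma(y)$. If $\delta\ge cd$, then $\Delta(y)\le C\gamma(y)^\beta\le CLd^{\beta-1}\gamma(y)$.

Suppose that $\delta<cd$, with $c$ small. On $(y-\delta,y+\delta)$ we have $\gamma(y)/2\le\gamma\le2\gamma(y)$. Thus Lemma \ref{lem:schauder} applies in the ball $B$ of radius $\delta$ centered at $(a(y),y)$. We take for $(\bar\nu_i)_{i\ge1}$ the point of $\LL_0$ with coordinates $(\re Z(y),0)$, and we define $\bar\nu_0$ by \eqref{eq:young}. This gives
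\[
\Delta(y)^2\le\frac C{L\delta^2}\sum_f\int_{S_f\cap B}|\nu_f-\bar\nu_f|^2 .
\]
Each $S_i\cap B$ is covered by $\varphi_i(\{|z-y|<C\delta\})$. There, by \eqref{eq:Y0},
\[
|\nu_i(\varphi_i(z))-\bar\nu_i|\le C|Y(z)-Y(y)|+C\Theta(y)\le C\Big(\delta d^{\beta-1}+\frac1d\int_{3I}\Xi+\Xi(\re z)+\Xi(y)\Big).
\]
By \eqref{eq:young} and the definition of $\Delta$, the same bound holds for $|\nu_0-\bar\nu_0|$ on the slice of the strip at height $\re z$. Let $\mathcal M$ be the Hardy--Littlewood maximal operator. For a.e.\ such $y$ we obtain
\[
\Delta(y)\le CL^{1/2}d^{\beta-1}\gamma(y)+CL^{-1/2}\big(\mathcal M(\Xi^2)(y)\big)^{1/2}.
\]
The lemma follows from the boundedness of $\mathcal M$ on $L^2$.
\end{proof}

\subsection{The Carleman estimate}\label{ss:carleman}
For $y_0\in\B$ with $|y_0|<r_0$, we define the height function
\[
H(y_0,R)=\Big(\frac1R\int_{y_0-R}^{y_0+R}\Big(\Theta(y)+\sup_{0<r<R}|W(y+\mathrm ir)|\Big)^4dy\Big)^{1/4}.
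\]
Since $W(y_0)=0$, we always have $H(y_0,R)\le CR^\beta$.

\begin{proposition}\label{prop:carleman}
There are $C,R_0>0$, independent of $E$, $y_0$ and the integer $n\ge1$, with the following property. Suppose that $H(y_0,\varrho)=O(\varrho^\alpha)$ as $\varrho\to0$, for some $\alpha>\frac n2-\frac14$. Then
\begin{equation}\label{eq:carleman}
\int_{y_0-R}^{y_0+R}\frac{\Theta(y)^4}{|y-y_0|^{2n}}\,dy\le CR^{1-2n}H(y_0,2R)^4\qquad\text{for all }R\le R_0 .
\end{equation}
\end{proposition}

\begin{proof}
Take $y_0=0$. We write $\|u\|=\||y|^{-n/2}u\|_{L^4(-R,R)}$ and $P=R^{1/4-n/2}H(0,2R)$. Let $\chi$ be a cutoff function equal to $1$ on $\{|z|\le R\}$ and supported in $\{|z|<2R\}$. Put $f=\chi z^{-n}W^2$ and $A=\|f^*\|_{L^2}^{1/2}$. By the hypothesis and a dyadic decomposition, $A$ and $\|\Theta\|$ are finite. Clearly
\begin{equation}\label{eq:c1}
\|\Theta\|\le A+\|\Delta\| .
\end{equation}

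We apply \eqref{eq:cauchy} to $f$ with $q=2$. This is allowed, since cutting $f$ off in $\{|z|<\varrho\}$ produces an error $O(\varrho^{1/2-n+2\alpha})$, which tends to zero. The factor $\chi z^{-n}$ is real on $\R$, so $\im f$ is controlled by \eqref{eq:bdry}. By \eqref{eq:dbar} and $|z|\ge|y|$,
\[
|\bar\partial f|\le Cr^{\beta-1}f^*(y)^{1/2}|y|^{-n/2}\Theta(y)+R^{-n}|\nabla\chi||W|^2 .
\]
H\"older's inequality then gives
\begin{equation}\label{eq:c2}
A^2\le CR^\beta\|\Theta\|^2+C\|\Theta\|\|\Delta\|+CR^\beta A(\|\Theta\|+P)+CP^2 .
\end{equation}

Next, divide $(-R,R)\setminus\{0\}$ into intervals $I$ of length $d=\dist(I,0)/(4n)$. The intervals $3I$ have bounded overlap, and on each of them $|y|^{-n/2}$ varies by a factor bounded independently of $n$. Moreover, $d^{\beta-1}\le CR^\beta n/|y|$ on $I$. If $LR^\beta$ is small, Lemma \ref{lem:strip} yields
\[
\|\Delta\|\le CLR^\beta\,\|n\gamma/y\|+CL^{-1/2}(\|\Theta\|+P).
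\]
Since $\gamma(0)=0$, Hardy's inequality gives $(\frac n2+\frac34)\|\gamma/y\|\le\|\gamma'\|\le C\|\Theta\|$. Therefore
\begin{equation}\label{eq:c3}
\|\Delta\|\le C(LR^\beta+L^{-1/2})(\|\Theta\|+P).
\end{equation}
We choose first $L$ large and then $R_0$ small. Then \eqref{eq:c1}, \eqref{eq:c2} and \eqref{eq:c3} imply $A+\|\Theta\|\le CP$, which gives \eqref{eq:carleman}.
\end{proof}

\subsection{Proof of the main theorem}\label{ss:proof}
Fix a point of $\B$, which we take to be $0$. We write $H(\varrho)=H(0,\varrho)$ and
\[
|f|_\varrho=\Big(\frac1\varrho\int_{-\varrho}^\varrho\sup_{0<r<\varrho}|f(y+\mathrm ir)|^2dy\Big)^{1/2}.
\]

\begin{lemma}\label{lem:order}
Either $H(\varrho)=O(\varrho^\alpha)$ for every $\alpha$, or there are an integer $n\ge1$ and a real $c_0\ne0$ such that
\begin{equation}\label{eq:lead}
|W^2-c_0z^n|_\varrho=o(\varrho^n),\qquad\varrho^{-1/4}\|\Delta\|_{L^4(-\varrho,\varrho)}=o(\varrho^{n/2}),\qquad H(\varrho)=O(\varrho^{n/2}).
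\end{equation}
\end{lemma}

\begin{proof}
Suppose that $H(\varrho)=O(\varrho^\alpha)$, as is the case for $\alpha=\beta$. Then $\gamma(y)=O(|y|^{1+\alpha})$. Lemma \ref{lem:strip} with $I=(-\varrho,\varrho)$ and $L=\varrho^{-\beta/2}$ gives
\begin{equation}\label{eq:gain}
\varrho^{-1/4}\|\Delta\|_{L^4(-\varrho,\varrho)}=O(\varrho^{\alpha+\beta/4}).
\end{equation}
Fix a non-integer $q\in(2\alpha+\beta/8,\,2\alpha+\beta/4)$. We split $W^2$ on $(-\varrho,\varrho)\times(0,\varrho)$ as we split $Y$ in the proof of Lemma \ref{lem:strip}, and use \eqref{eq:bdry}, \eqref{eq:dbar}, \eqref{eq:cauchy} and \eqref{eq:gain}. This gives a function $\Phi_\varrho$, holomorphic in $(-\varrho,\varrho)^2$ and real on the real axis, with $|W^2-\Phi_\varrho|_\varrho=O(\varrho^q)$.

We apply Cauchy's estimates to $\Phi_\varrho-\Phi_{\varrho/2}$ and sum over the dyadic scales. The Taylor coefficients of $\Phi_\varrho$ of order $j<q$ converge at the rate $\varrho^{q-j}$. The derivative of order $\lceil q\rceil$ is $O(\varrho^{q-\lceil q\rceil})$ on $(-\varrho/2,\varrho/2)^2$. Hence there is a real polynomial $\Phi$ of degree less than $q$ with $|W^2-\Phi|_\varrho=O(\varrho^q)$.

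If $\Phi\ne0$, its lowest term $c_0z^n$ has $2\alpha\le n<q$, and \eqref{eq:lead} follows using \eqref{eq:gain}. If $\Phi=0$, then $H(\varrho)=O(\varrho^{\alpha+\beta/16})$, and we repeat the argument.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
\emph{Proof of (B).} In the first case of Lemma \ref{lem:order}, we let $n\to\infty$ in \eqref{eq:carleman} and find $\Theta=0$ on $(-R_0,R_0)$. Then the gap and the slack vanish there, so $(-R_0,R_0)\subset\B$.

In the second case, we claim that $0$ is isolated in $\B$. Otherwise, take $y_j\in\B$ with $\varrho_j=|y_j|\to0$ and, say, $y_j>0$. Since $\beta>1/4$, Proposition \ref{prop:carleman} applies at $y_j$ with exponent $1$ and $R=\varrho_j$. As $H(y_j,2\varrho_j)\le CH(3\varrho_j)$, we obtain after rescaling
\[
\int_0^2\frac{|\varrho_j^{-n}W(\varrho_jt)^2|^2}{|t-1|^2}\,dt\le C .
\]
By \eqref{eq:lead} and Fatou's lemma, $c_0^2t^{2n}|t-1|^{-2}$ would be integrable on $(0,2)$, which is false.

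The set of non-isolated points of $\B$ is thus both open and closed in $(-r_0,r_0)$. This proves the alternative in (B). The remaining claims follow from Proposition \ref{prop:structure} and Remark \ref{rem:analytic}.

\emph{Proof of (A).} Away from $\B$, the stable case of Proposition \ref{prop:structure} applies. If $\B$ is the whole interval, then $Y$ extends holomorphically by Remark \ref{rem:analytic}, and the normals are Lipschitz. It remains to consider an isolated point $0\in\B$, where $H(\varrho)=O(\varrho^{1/2})$. We apply the argument of Lemma \ref{lem:order} to $Y$ in place of $W^2$, with $q=1/2$, and obtain $|Y-Y(0)|_\varrho=O(\varrho^{1/2})$. So the sheets contribute $O(r^3)$ to the left side of \eqref{eq:decay}. The strip has area $O(r^{2+\beta})$ and contributes $O(r^{2+3\beta})=O(r^3)$. Remark \ref{rem:half} now gives (A).

\emph{Proof of (C).} Let $W_\varrho(z)=\varrho^{-n/2}W(\varrho z)$. By \eqref{eq:dbar} and \eqref{eq:lead}, $\bar\partial W_\varrho\to0$ in $L^1$ up to the boundary, and in $L^4$ locally in $\{r>0\}$. Along a subsequence, $W_\varrho$ therefore converges locally uniformly in $\{r>0\}$ to a holomorphic function $W_\infty$ with $W_\infty^2=c_0z^n$. By Stokes' formula, the boundary values converge weakly in $L^4_{\rm loc}$.

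Let $G$ be the harmonic function with $G(0)=0$, $\partial_yG=-\im W_\infty$ and $\partial_rG=-\re W_\infty$. It is homogeneous of degree $\lambda=1+n/2$. By Lemma \ref{lem:chart}(iii) and \eqref{eq:lead},
\[
\varrho^{-\lambda}(a-b)(\varrho y)\to V(0)\,G(y)\qquad\text{for real }y.
\]
Since $(a-b)\cdot\tau_0\ge0$, we have $G\ge0$ on $\R$. We now use Lemma \ref{lem:chart}(i). On a side of $0$ where the heights are closed, $G=0$ and $\partial_rG<0$. On a side where they are open, $\partial_rG=0$, and so $G=\lambda^{-1}|c_0|^{1/2}|y|^\lambda$, independently of the subsequence.

Measure the polar angle $\phi$ from an open side. Then $G$ is a positive multiple of $|z|^\lambda\cos\lambda\phi$. If the other side is open, then $\cos\lambda\pi=1$ and $\lambda=2j$. If it is closed, then $\sin\lambda\pi=-1$ and $\lambda=2j-\frac12$.
\end{proof}

\section{Four fluids and optimality}
In this last section we deduce Theorem \ref{thm:four} from a classification of the cylindrical cones, and we construct the examples of Theorem \ref{thm:example}.

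\subsection{Four fluids}
The next lemma is close to the results of \cite{Fu} on calibrations of planar cones. We include the short proof.

\begin{lemma}\label{lem:cones}
Let $m=4$ and let the tensions be non-planar. Every minimizing cone which is invariant along a line is a single fluid, a pair of half-spaces, or the cone of a junction.
\end{lemma}

\begin{proof}
The cross-section is a planar minimizing cone with finitely many rays $\tau_1,\dots,\tau_k$, and $\sum\sigma_i\tau_i=0$ by stationarity. We may assume $k\ge3$. The vectors $\sigma_i\tau_i^\perp$ are then the sides of a strictly convex polygon, whose vertices $p_1,\dots,p_k$ correspond to the sectors.

Take two non-adjacent sectors $i,j$, and let $\tilde\sigma$ be the tension between their fluids, with $\tilde\sigma=0$ if the fluids are the same. Open a segment of length $\gamma$ between them as in Section \ref{ss:models}, and bend the rays back to their positions. The energy changes by $\gamma(\tilde\sigma-|p_i-p_j|)+O(\gamma^2)$. Hence $|p_i-p_j|\le\tilde\sigma$. In particular, the fluids are distinct and $k\le4$. If $k=4$, equality cannot hold for both diagonals, because the tensions are non-planar. So $p$ is a junction.

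If $k=3$, let $p_4$ minimize $\Psi(q)=\max_{i\le3}(|q-p_i|-\sigma_{i4})$ over $q\in\R^2$. If $\Psi(p_4)<0$, we obtain a stable junction, after moving $p_4$ slightly if necessary. Suppose that $\Psi(p_4)\ge0$. Then $0$ is a convex combination of the unit vectors $(p_4-p_i)/|p_4-p_i|$, taken over the indices that attain the maximum. No two of these vectors are opposite, since this would give $\sigma_{ij}\ge\sigma_{i4}+\sigma_{j4}$. So all three indices attain the maximum, and $p_4$ lies inside the triangle. Since the tensions are non-planar, $\Psi(p_4)>0$.

Now partition the plane according to the largest of $p_1\cdot x$, $p_2\cdot x$, $p_3\cdot x$ and $p_4\cdot x+1$. This partition differs from the cone in a triangle. With the weights $|p_i-p_j|$, both are calibrated and have the same energy. Since $\sigma_{i4}<|p_i-p_4|$, the cone is not minimizing, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:four}]
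Let $V$ be the set of points at which no tangent cone is invariant along a line. Near any other point, the conclusion follows from Lemma \ref{lem:cones}, (K2), Proposition \ref{prop:structure}, Remark \ref{rem:analytic} and Theorem \ref{thm:main}.

Suppose that distinct points $X_j\in V$ converge to $X\in\Omega$. Rescale $E$ around $X$ by $|X_j-X|$. Along a subsequence, the rescalings converge to a minimizing cone, and the points $X_j$ to a point $X_\infty$ of the unit sphere. Any tangent cone of the limit at $X_\infty$ is invariant along a line. In a small fixed ball around $X_\infty$, the rescalings are thus eventually close to one of the cones of Lemma \ref{lem:cones}. By (K2) or Proposition \ref{prop:structure}, this gives $X_j\notin V$ for large $j$, a contradiction.
\end{proof}

\subsection{A splitting of order \texorpdfstring{$3/2$}{3/2}}
\begin{proof}[Proof of Theorem \ref{thm:example}]
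Let $G=\re(y+\mathrm ir)^{3/2}$ and $h^*=G\omega$. The function $G$ satisfies \eqref{eq:signorini}. Hence $h^*$ is the unique minimizer of the Dirichlet energy with its own boundary values and with trace in $\T+\R_+\omega^0$. Put $U_j=Q_j\times(-j,j)$, $K=K(p^0)$ and $\delta=\sqrt\eps$.

Consider the partition of $U_2$ given in $Q_\delta$ by the models with offsets $\eps h^*(0,y)$, and outside $Q_\delta$ by the graphs of $\eps h^*(r-\delta,y)$. Let $E^\eps$ minimize $\F$ among the partitions which agree with it outside $U_1$. By \eqref{eq:sweep},
\begin{equation}\label{eq:upper}
\limsup_{\eps\to0}\eps^{-2}\mu_{p^0}(E^\eps;U_2)\le\frac12\int_{(0,2)\times(-2,2)}|\nabla h^*|^2 .
\end{equation}
Lemma \ref{lem:planar}, applied to the slices, gives $|E^\eps\triangle K|\le C\eps$. It also shows that the part of this set outside any fixed neighborhood of the interface of $K$ has volume $O(\eps^2)$. By Lemma \ref{lem:compact}, applied locally in $U_1$, the graphs divided by $\eps$ converge along a subsequence to a map $h$ with trace in $\T+\R_+\omega^0$. Outside $U_1$ they converge to $h=h^*$.

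We check that $h$ has no jump across $\partial U_1$. The fields $\eps^{-1}\sum p^0_i(1_{E_i^\eps}-1_{K_i})$ converge, along a subsequence, to a measure $\Pi$ carried by the interface of $K$. Their curls are bounded by the measures $C\eps^{-1}|\nu_{ij}-\n_{ij}|\HH^2|_{\Sigma_{ij}}$. Since the excess tends to zero, the energy measures of $E^\eps$ converge to that of $K$. By the Cauchy--Schwarz inequality, $\operatorname{curl}\Pi$ is thus absolutely continuous with respect to the area measure of $K$. So on each sheet $\Pi$ is normal, with a density in $W^{1,1}_{\rm loc}$. Off $\partial U_1$ this density is $-\sigma_ih_i$, and therefore $h$ has no jump. Now \eqref{eq:upper} and lower semicontinuity give $h=h^*$.

We apply Proposition \ref{prop:structure} in a small fixed ball around the origin. The functions $(\nu_i-\n_i)/\eps$ are bounded in $C^\beta$, so they converge uniformly to $-\nabla h_i^*$. By \eqref{eq:dW},
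\[
W(y)/\eps\to-|\omega|^2(\partial_rG+\mathrm i\,\partial_yG)\qquad\text{uniformly near }y=0 .
\]
The limit has modulus $c|y|^{1/2}$. It is real for $y<0$ and imaginary for $y>0$. Since $\Delta=o(\eps)$, Lemma \ref{lem:chart}(i) shows that each small $y>0$ is eventually open, and each small $y<0$ is eventually closed. Hence $\B$ is locally finite and contains points $y_\eps\to0$.

Suppose that the integer $n$ of \eqref{eq:lead} at $y_\eps$ is at least $2$ along a sequence. Then \eqref{eq:carleman} holds at $y_\eps$ with exponent $2$ and a fixed radius $R$, and $H(y_\eps,2R)\le C\eps$. Dividing by $\eps^4$ and using Fatou's lemma, we find that $|y|^{-2}$ is integrable near $0$, which is false. So $n=1$ for small $\eps$, and the edges split at $y_\eps$ with order $3/2$. A fixed dilation turns $E^\eps$ into a minimizer in $B_1$.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{Al} F.~J. Almgren, \emph{Existence and regularity almost everywhere of solutions to elliptic variational problems with constraints}, Mem. Amer. Math. Soc. 165 (1976).
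\bibitem{AB} L. Ambrosio, A. Braides, \emph{Functionals defined on partitions in sets of finite perimeter II}, J. Math. Pures Appl. 69 (1990).
\bibitem{AC} I. Athanasopoulos, L.~A. Caffarelli, \emph{Optimal regularity of lower dimensional obstacle problems}, Zap. Nauchn. Sem. POMI 310 (2004).
\bibitem{Ca} T. Carleman, \emph{Sur les syst\`emes lin\'eaires aux d\'eriv\'ees partielles du premier ordre \`a deux variables}, C. R. Acad. Sci. Paris 197 (1933).
\bibitem{CS} H. Chang-Lara, O. Savin, \emph{Boundary regularity for the free boundary in the one-phase problem}, Contemp. Math. 723 (2019).
\bibitem{CES} M. Colombo, N. Edelen, L. Spolaor, \emph{The singular set of minimal surfaces near polyhedral cones}, J. Differential Geom. 120 (2022).
\bibitem{DMS} C. De Lellis, P. Minter, A. Skorobogatova, \emph{Fine structure of singularities in area-minimizing currents mod$(q)$}, arXiv:2403.15889.
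\bibitem{DSV1} G. De Philippis, L. Spolaor, B. Velichkov, \emph{Regularity of the free boundary for the two-phase Bernoulli problem}, Invent. Math. 225 (2021).
\bibitem{DSV2} G. De Philippis, L. Spolaor, B. Velichkov, \emph{(Quasi-)conformal methods in two-dimensional free boundary problems}, arXiv:2110.14075.
\bibitem{FSV1} L. Ferreri, L. Spolaor, B. Velichkov, \emph{On the fine structure of the solutions to nonlinear thin two-membrane problems in 2D}, arXiv:2405.05799.
\bibitem{FSV2} L. Ferreri, L. Spolaor, B. Velichkov, \emph{Fine structure of the two-phase Bernoulli free boundaries in 2D}, arXiv:2604.23843.
\bibitem{FV} L. Ferreri, B. Velichkov, \emph{A one-sided two phase Bernoulli free boundary problem}, arXiv:2309.01749.
\bibitem{FHLS} J. Fischer, S. Hensel, T. Laux, T.~M. Simon, \emph{The local structure of the energy landscape in multiphase mean curvature flow}, arXiv:2003.05478.
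\bibitem{Fu} D. Futer, A. Gnepp, D. McMath, B. Munson, T. Ng, S.-H. Pahk, C. Yoder, \emph{Cost-minimizing networks among immiscible fluids in $\R^2$}, Pacific J. Math. 196 (2000).
\bibitem{HW} P. Hartman, A. Wintner, \emph{On the local behavior of solutions of non-parabolic partial differential equations}, Amer. J. Math. 75 (1953).
\bibitem{KNS} D. Kinderlehrer, L. Nirenberg, J. Spruck, \emph{Regularity in elliptic free boundary problems I}, J. Analyse Math. 34 (1978).
\bibitem{LM} G. Lawlor, F. Morgan, \emph{Paired calibrations applied to soap films, immiscible fluids, and surfaces or networks minimizing other norms}, Pacific J. Math. 166 (1994).
\bibitem{Le} G.~P. Leonardi, \emph{Infiltrations in immiscible fluids systems}, Proc. Roy. Soc. Edinburgh Sect. A 131 (2001).
\bibitem{Lw} H. Lewy, \emph{On the coincidence set in variational inequalities}, J. Differential Geom. 6 (1972).
\bibitem{Mo} F. Morgan, \emph{Immiscible fluid clusters in $\R^2$ and $\R^3$}, Michigan Math. J. 45 (1998).
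\bibitem{S1} L. Simon, \emph{Cylindrical tangent cones and the singular set of minimal submanifolds}, J. Differential Geom. 38 (1993).
\bibitem{S2} L. Simon, \emph{Schauder estimates by scaling}, Calc. Var. Partial Differential Equations 5 (1997).
\bibitem{St} E.~M. Stein, \emph{Singular Integrals and Differentiability Properties of Functions}, Princeton University Press, 1970.
\bibitem{Ta} J.~E. Taylor, \emph{The structure of singularities in soap-bubble-like and soap-film-like minimal surfaces}, Ann. of Math. 103 (1976).
\bibitem{W1} B. White, \emph{Regularity of the singular sets in immiscible fluid interfaces and solutions to other Plateau-type problems}, Proc. Centre Math. Anal. Austral. Nat. Univ. (1986).
\bibitem{W2} B. White, \emph{Existence of least-energy configurations of immiscible fluids}, J. Geom. Anal. 6 (1996).
\end{thebibliography}

\end{document}
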